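\documentclass[11pt]{article}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbf M}
\newcommand{\Sm}{\mathbf S}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Soliton resolution for the Korteweg--de Vries equation in $H^{-1}(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation
$$q_t+q_{xxx}-6qq_x=0$$
on the line, with arbitrary real initial data in $H^{-1}(\R)$, the largest space $H^s$ in which it is well posed. We prove that as $t\to\infty$ the solution splits into solitons and a dispersive wave, with an error that tends to zero in $H^{-1}$. There is one soliton for each negative eigenvalue of the associated Schr\"odinger operator, so there may be infinitely many. The amplitude of the wave is explicit, and so is its phase up to a slowly varying correction. For data in $L^2$ the error tends to zero in $L^2$, and we find the displacement of each soliton, which is in general unbounded. No decay, smallness or genericity is assumed.

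The main step is a local analysis at the stationary point, where the transmission coefficient of a half-line behaves like the Szeg\H{o} function of a weight with a jump. The local model is solved by confluent hypergeometric functions. Compactness in a Hardy space replaces the deformation of contours, and a trace formula shows that the local limits account for the whole solution.
\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

The experiments of Zabusky and Kruskal \cite{ZK} on the Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
q_t+q_{xxx}-6qq_x=0,\qquad q(0,\cdot)=q_0,
\end{equation}
are the origin of the soliton resolution conjecture: a solution that is localized in a natural sense should eventually separate into solitons and a dispersive tail. For smooth and rapidly decaying data this is confirmed by the inverse scattering transform \cite{GGKM}. The emergence of the solitons was proved by Eckhaus and Schuur \cite{ES}. The tail was computed in \cite{AS,ZM} and justified by the steepest descent method of Deift and Zhou \cite{DZ,DVZ,GT}. These results need weighted decay of $q_0$, which makes the number of eigenvalues finite and the reflection coefficient regular.

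The equation is well posed for much more general data. Killip and Vi\c{s}an \cite{KV} proved that the solution map extends from the real Schwartz class to a continuous map $\R\times H^{-1}(\R)\to H^{-1}(\R)$, and this extension is what we call the solution of \eqref{kdv}. Well-posedness fails in $H^s$ for $s<-1$ \cite{Mo}. In spaces without weights, the descriptions of the long-time behavior that we know concern data close to solitons. They include asymptotic stability in $H^1$, $L^2$ and $H^{-1}$ \cite{MMT,MV,BK} and orbital stability of multisolitons in $H^{-1}$ \cite{KV2}, and they do not describe the tail. For a general $q_0\in L^2$ there may be infinitely many eigenvalues and embedded singular spectrum, and the usual Jost solutions need not exist.

More is known for some related equations. Soliton resolution holds for the focusing nonlinear Schr\"odinger (NLS) equation with generic weighted data \cite{BJM}, and for the Benjamin--Ono equation \cite{GGM}; see \cite{PT} for rough data in the latter case. The result closest to ours is due to X.~Chen \cite{Ch} and concerns the defocusing NLS equation, which has no solitons. It represents every $L^2$ solution asymptotically as a wave with amplitude given by the transmission coefficient, and shows that the classical ansatz with a fixed profile can fail.

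In this paper we prove soliton resolution for \eqref{kdv} for all data in $H^{-1}$. Our local analysis resembles the scheme used by Foulqui\'e Moreno, Mart\'{\i}nez-Finkelshtein and Sousa \cite{FMS}, after Its and Krasovsky \cite{IK}, for polynomials orthogonal with respect to a weight with a jump. There one magnifies a neighborhood of the jump and obtains a Riemann--Hilbert problem with constant data, solved by confluent hypergeometric functions. The rest of the weight enters the leading local term only through a phase. In our problem the jump sits at the stationary point, where the modulus of the transmission coefficient of a half-line passes from $1$ to that of the whole line. Our data are merely measurable, so no parametrix can be matched with a small error. We show instead that the magnified problem converges weakly at almost every point, and that the limit determines the local shape of the solution up to a phase.

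\subsection{Asymptotics for data in $H^{-1}$}

All potentials below are real. For $q_0\in H^{-1}(\R)$ the operator $-\partial_x^2+q_0$ is defined by its quadratic form. Its negative spectrum consists of simple eigenvalues $-\kappa_j^2$, where $\kappa_1>\kappa_2>\dots>0$; the list may be empty, finite or infinite. For a Schwartz potential with transmission coefficient $T$ we set
$$
\nu(k)=-\frac1{2\pi}\log|T(k)|^2\ge0,\qquad k>0.
$$
The next proposition extends this definition.

\begin{proposition}\label{prop:data}
Let Schwartz potentials $q_n$ converge to $q_0$ in $H^{-1}$. Then the corresponding functions $\nu_n$ converge in $L^1\big((0,\infty),k^2(1+k^2)^{-1}dk\big)$ to a function $\nu$ that depends only on $q_0$. Moreover, $\sum\kappa_j^3<\infty$. If $q_0\in L^2$, then
\begin{equation}\label{traceL2}
\int_\R q_0^2\,dx=\frac{16}3\sum_j\kappa_j^3+16\int_0^\infty k^2\nu(k)\,dk .
\end{equation}
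\end{proposition}

For Schwartz potentials \eqref{traceL2} is due to Zakharov and Faddeev \cite{ZF}. Sum rules of this type for $L^2$ potentials go back to \cite{DK,KS}, and for the Dirac operator with an $L^2$ potential the scattering data are constructed as limits in measure in \cite{BD}. We include a proof because we need the $H^{-1}$ version, with equality.

For $t>0$ and $x<0$ let
\begin{equation}\label{defk}
k=k(t,x)=\sqrt{\frac{-x}{12t}},\qquad \Theta(t,x)=16\,t\,k^3,
\end{equation}
and put $k=\Theta=0$ for $x\ge0$. Given real functions $x_j(t)$ and $\omega(t,x)$, define
\begin{equation}\label{ansatz}
q^{J,K}(t,x)=-\sum_{j\le J}2\kappa_j^2\sech^2\big(\kappa_j(x-x_j(t))\big)
+\mathbf 1_{\{0<k\le K\}}\sqrt{\frac{4k\,\nu(k)}{3t}}\,\cos\big(\Theta(t,x)+\omega(t,x)\big).
\end{equation}

\begin{thm}\label{thm:main}
Let $q$ be the solution of \eqref{kdv} with $q_0\in H^{-1}(\R)$. There exist real functions $x_j(t)$ and $\omega(t,x)$, the latter Lipschitz in $x$, such that
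\begin{equation}\label{slow}
x_j(t)=4\kappa_j^2t+o(t^{1/2}),\qquad \|\partial_x\omega(t,\cdot)\|_{L^\infty}=o(t^{-1/2}),\qquad t\to\infty,
\end{equation}
and
$$
\lim_{J,K\to\infty}\ \limsup_{t\to\infty}\big\|q(t)-q^{J,K}(t)\big\|_{H^{-1}}=0 .
$$
\end{thm}

\begin{remark}
Over a distance $t^{1/2}$ the phase $\Theta$ departs from a linear function by an amount of order one, while $\omega$ changes by $o(1)$. Thus the theorem determines the amplitude, the local wave number and the chirp of the tail. It does not identify $\omega$ and gives no rate of convergence. For rapidly decaying data both are provided by \cite{DVZ,GT}, and $\omega$ then contains a multiple of $\nu\log t$. The limit $t\to-\infty$ is covered by the symmetry $(t,x)\mapsto(-t,-x)$.
\end{remark}

\subsection{Square integrable data}

For $q_0\in L^2$ the second term of \eqref{ansatz} belongs to $L^2$ also when $K=\infty$, by \eqref{traceL2}.

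\begin{thm}\label{thm:L2}
If $q_0\in L^2(\R)$, then the functions in Theorem~\ref{thm:main} can be chosen so that
$$
\lim_{J\to\infty}\ \limsup_{t\to\infty}\big\|q(t)-q^{J,\infty}(t)\big\|_{L^2}=0
$$
and, for each $j$,
\begin{equation}\label{shift}
x_j(t)=4\kappa_j^2t-\frac1{2\kappa_j^2}\int_0^{4\kappa_j^2t}q_0(x)\,dx+O(t^{1/3}).
\end{equation}
\end{thm}

\begin{remark}
The potential $q_0=-(1+x^2)^{-\theta/2}$ with $\frac12<\theta<\frac23$ has negative eigenvalues, and \eqref{shift} shows that $x_j(t)-4\kappa_j^2t$ is of order $t^{1-\theta}$. Hence the solitons need not have limiting phase shifts, and the exponent $1/2$ in the first relation of \eqref{slow} cannot be lowered.
\end{remark}

\begin{corollary}\label{cor:mass}
If $q_0\in L^2(\R)$, then as $t\to\infty$
$$
t\,q(t,t\xi)^2\,d\xi\ \longrightarrow\ \frac23\,k\,\nu(k)\,\mathbf 1_{\{\xi<0\}}\,d\xi+\frac{16}3\sum_j\kappa_j^3\,\delta_{4\kappa_j^2},\qquad k=\sqrt{-\xi/12},
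$$
against bounded continuous functions. In particular, $\int_{|x|\le R(t)}q(t,x)^2dx\to0$ whenever $R(t)=o(t)$.
\end{corollary}

Virial arguments give local decay along a sequence of times, in narrower windows \cite{MP}. Corollary~\ref{cor:mass} shows that no mass stays in the self-similar and collisionless shock regions. The focusing NLS equation behaves differently: it has $L^2$ solutions that form no solitons and decay only like $t^{-1/3}$ \cite{BM}.

\subsection{The local model}

Let $\C_+$ be the upper half plane and $P$ its harmonic measure at $i$. We denote by $H^p(P)$ the Hardy space of the disk, transferred to $\C_+$ by the Cayley transform, and we set $\sigma_3=\operatorname{diag}(1,-1)$. Fix $\tau>0$ and $a_0,b_0\in\C$ with $|a_0|^2-|b_0|^2=1$. We look for $Q\in L^2_{\rm loc}(\R)$ and a matrix
$$
\M(y,\zeta)=\begin{pmatrix}A_-&B_+\\B_-&A_+\end{pmatrix},\qquad y\in\R,\ \zeta\in\C_+,
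$$
with the following properties.
\begin{enumerate}
\item[(M1)] For each $y$ the entries of $\M(y,\cdot)$ belong to $H^{3/2}(P)$, and $\det\M\equiv a_0$.
\item[(M2)] For each $\zeta$ the matrix $\M$ is locally absolutely continuous in $y$, and
$$\partial_y\M=-i\zeta[\sigma_3,\M]+\begin{pmatrix}0&Q\\ \overline Q&0\end{pmatrix}\M .$$
\item[(M3)] For each $y$ and almost every $\zeta\in\R$ the boundary values satisfy
$$(A_-,B_-)=a_0\,(\overline{A_+},\overline{B_+})+b_0\,e^{i(4\tau\zeta^2+2\zeta y)}\,(B_+,A_+).$$
\end{enumerate}
No normalization at $\zeta=\infty$ is imposed.

\begin{proposition}\label{prop:model}
Let $\nu_0=\pi^{-1}\log|a_0|$. Problem {\rm(M1)--(M3)} has a solution with bounded entries. For every solution there is a constant $\alpha\in\C$ such that
$$
Q(y)=\alpha\,e^{iy^2/(4\tau)},\qquad|\alpha|^2=\frac{\nu_0}{2\tau}.
$$
\end{proposition}

The explicit solution is the parabolic cylinder model of Its \cite{It}. Its entry $A_-$ behaves at infinity like $\zeta^\lambda$ with $\lambda=i\log|a_0|/\pi$, which is the exponent of \cite{FMS} for the jump parameter $c=|a_0|$.

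The local limits are found in Section~\ref{sec:analysis}. They give lower bounds for the mass near the solitons and along almost every ray of negative velocity. In Section~\ref{sec:proofs} we add up these bounds and prove the theorems. Passing from weak to strong convergence by exhausting a conserved norm is a standard device, and magnifying Weyl functions at a typical point of the spectrum is the idea of \cite{ELS}. Proposition~\ref{prop:model} is proved in Section~\ref{sec:model}.

\section{The scattering analysis}\label{sec:analysis}

We write $\|\cdot\|$ for the norm of $L^2(\R)$ and take $\|f\|_{H^{-1}}=\|(\partial+2)^{-1}f\|$. All the statements above are invariant under the scaling $q\mapsto\lambda^2q(\lambda^3t,\lambda x)$, and for $\lambda\le1$ this scaling multiplies the $H^{-1}$ norm of $q_0$ by at most $\lambda^{1/2}$. We may therefore assume that
$$
\|q_0\|_{H^{-1}}<1/10 .
$$

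\subsection{First transformations}

We recall the classical facts about Schwartz potentials \cite{GGKM,ZF,DT}. Let $f_\pm(x,k)\sim e^{\pm ikx}$, $x\to\pm\infty$, be the Jost solutions of $-\psi''+q\psi=k^2\psi$. For real $k\ne0$ we have $f_-=a\overline{f_+}+bf_+$ with $|a|^2-|b|^2=1$. Here $a=1/T$ extends to $\C_+$,
\begin{equation}\label{disp}
a(k)=\prod_j\frac{k-i\kappa_j}{k+i\kappa_j}\ \exp\left(\frac{2k}i\int_0^\infty\frac{\nu(s)\,ds}{s^2-k^2}\right),
\end{equation}
and $2\gamma\log a(i\gamma)\to\int q$ as $\gamma\to\infty$. Under \eqref{kdv} the functions $e^{\pm4ik^3t}f_\pm$ satisfy
\begin{equation}\label{lax}
\psi_t=(2q+4k^2)\psi_x-q_x\psi .
\end{equation}
The function $a$ is constant in time and $b(t,k)=b(0,k)e^{8ik^3t}$. The normalized eigenfunction for $-\kappa_j^2$ equals $c_\pm e^{\pm4\kappa_j^3t}f_\pm(t,x,i\kappa_j)$ with constants $c_\pm$.

Our first transformation is that of Gardner and Miura \cite{MGK}. For $\gamma\ge1$ consider the equation
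$$
q=w'+2\gamma w+w^2 .
$$
The convolution kernel of $(\partial+2\gamma)^{-1}$ has $L^2$ norm $\frac12\gamma^{-1/2}$. Hence, if $\|q\|_{H^{-1}}\le1/4$, the map $w\mapsto(\partial+2\gamma)^{-1}(q-w^2)$ is a contraction of the ball $\|w\|\le1/2$. Its fixed point $w_\gamma$ is a Lipschitz function of $q\in H^{-1}$, and
\begin{equation}\label{wgamma}
\|w_\gamma\|\le2\|(\partial+2\gamma)^{-1}q\| .
\end{equation}
We write $\G(w)=w'+2w+w^2$. This map is Lipschitz from bounded sets of $L^2$ to $H^{-1}$. Let $w_0$ be the fixed point for $q_0$ and $\gamma=1$, so that $q_0=\G(w_0)$ and $\|w_0\|<1/5$.

If $q$ is Schwartz, then so is $w_\gamma(x)=\int_{-\infty}^x\exp\big(-\int_y^x(2\gamma+w_\gamma)\big)q(y)\,dy$, and
$$
f_-(x,i\gamma)=\exp\Big(\gamma x+\int_{-\infty}^xw_\gamma\Big).
$$
It follows that $\kappa_1<\gamma$, that $\log a(i\gamma)=\int w_\gamma$, and that $\|w_\gamma\|^2=\int q-2\gamma\log a(i\gamma)$. By \eqref{disp} we have $\int q=-4\sum\kappa_j+4\int_0^\infty\nu$, and therefore
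\begin{equation}\label{trace}
\|w_\gamma\|^2=\sum_j\gamma\,E(\kappa_j/\gamma)+4\int_0^\infty\frac{s^2\nu(s)}{s^2+\gamma^2}\,ds,
\qquad E(\kappa)=2\log\frac{1+\kappa}{1-\kappa}-4\kappa .
\end{equation}
Note that $E(\kappa)\ge\frac43\kappa^3$ and $E(\kappa)=\frac43\kappa^3+O(\kappa^5)$. In particular, $\|w_1\|\le1/5$ forces $\kappa_1<1/2$.

For $w\in L^2$ the operator with potential $\G(w)$ has the quadratic form
\begin{equation}\label{form}
\int|\psi'-(1+w)\psi|^2-|\psi|^2,\qquad\psi\in H^1(\R).
\end{equation}
By the min-max principle each $\kappa_j$ is a continuous function of $w\in L^2$, if we set $\kappa_j=0$ when there are fewer than $j$ eigenvalues.

The second transformation is the substitution $\psi=u_1+u_2$, $\psi'-w\psi=ik(u_2-u_1)$. It turns $-\psi''+\G(w)\psi=k^2\psi$ into a system that is linear in $w$:
\begin{equation}\label{sys}
u'=-i\Big(k-\frac wk\Big)\sigma_3u+w\begin{pmatrix}0&1+i/k\\1-i/k&0\end{pmatrix}u .
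\end{equation}

\subsection{The Riemann--Hilbert relation}

Let $w\in L^1$, $\Im k\ge0$ and $k\neq0$. We write the Jost solutions of \eqref{sys} as
\begin{equation}\label{jost}
u^-=\exp\Big(-ikx+\frac ik\int_{-\infty}^xw\Big)\binom{A_-}{B_-},\qquad
u^+=\exp\Big(ikx+\frac ik\int_x^\infty w\Big)\binom{B_+}{A_+},
\end{equation}
where $A_\pm\to1$ and $B_\pm\to0$ as $x\to\pm\infty$. Then $u_1^\pm+u_2^\pm=f_\pm$. The matrix $\M(x,k)=\left(\begin{smallmatrix}A_-&B_+\\B_-&A_+\end{smallmatrix}\right)$ satisfies
\begin{equation}\label{Mode}
\partial_x\M=-i\Big(k-\frac wk\Big)[\sigma_3,\M]+w\begin{pmatrix}0&1+i/k\\1-i/k&0\end{pmatrix}\M .
\end{equation}
With $a=\det(u^-,u^+)$, and $b$ defined for real $k$ by $f_-=a\overline{f_+}+bf_+$, we introduce the renormalized data
$$
\hat a=a\exp\Big(-\frac ik\int_\R w\Big),\qquad
\hat b=b\exp\Big(\frac ik\int_0^\infty w-\frac ik\int_{-\infty}^0w\Big).
$$
Then $\det\M=\hat a$, and for real $k$
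\begin{equation}\label{rel}
(A_-,B_-)=\hat a\,(\overline{A_+},\overline{B_+})+\beta\,(B_+,A_+),\qquad
\beta=\hat b\exp\Big(2ikx-\frac{2i}k\int_0^xw\Big).
\end{equation}
Observe that $A_-(x,\cdot)$ and $A_+(x,\cdot)$ are the functions $\hat a$ of the potentials $w\mathbf 1_{(-\infty,x)}$ and $w\mathbf 1_{(x,\infty)}$.

\begin{lemma}\label{lem:small}
Let $w\in L^1\cap L^2$, $\|w\|\le1/5$, $\nu=\pi^{-1}\log|a|$, and $I=[k_1,k_2]\subset(0,\infty)$. Then
\begin{enumerate}
\item[(i)] $\sum_jE(\kappa_j)+4\int_0^\infty s^2(1+s^2)^{-1}\nu(s)\,ds\le\|w\|^2$;
\item[(ii)] $|\hat a(k)|\ge c_I>0$ for $\Re k\in I$ and $0\le\Im k\le k_2$;
\item[(iii)] for $\delta>0$, the set $\{k\in I:|\hat a-1|+|\hat b|>\delta\}$ has measure at most $C_{I,\delta}\|w\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $a$ and $b$ depend continuously on $w\in L^1$, locally uniformly in $k\ne0$. By approximation and Fatou's lemma we may assume that $w$ is Schwartz. Then (i) is \eqref{trace}. Since $\int w=\log a(i)$, formula \eqref{disp} gives
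$$
\log\hat a(k)=\sum_j\Big(\log\frac{k-i\kappa_j}{k+i\kappa_j}-\frac ik\log\frac{1-\kappa_j}{1+\kappa_j}\Big)
+\frac2i\int_0^\infty\frac{(1+k^2)\,s^2\,\nu(s)}{k\,(s^2-k^2)(1+s^2)}\,ds .
$$
Let $k$ lie in the rectangle of (ii), and put $I'=[k_1/2,2k_2]$. The $j$th term of the sum is $O(\kappa_j^3)$. The factor multiplying $\nu$ in the integral is $O(s^2/(1+s^2))$ for $s\notin I'$, and equals $\frac1{2(s-k)}+O(1)$ for $s\in I'$. By (i),
$$
\log\hat a(k)=\frac1i\int_{I'}\frac{\nu(s)\,ds}{s-k}+O(\|w\|^2).
$$
The first term has nonnegative real part, which proves (ii). Part (iii) follows from (i), from $|\hat b|^2=e^{2\pi\nu}-1$, and from the weak type $(1,1)$ of the Cauchy transform.
\end{proof}

\subsection{Rough potentials. Proof of Proposition~\ref{prop:data}}\label{sec:rough}

Let $q_n\to q_0$ be as in the proposition, with $\|q_n\|_{H^{-1}}<1/10$. Let $w_n\to w_0$ be the corresponding fixed points for $\gamma=1$. We prove somewhat more than was stated.

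\begin{lemma}\label{lem:rough}
The functions $\hat a_n$, $\hat b_n$ converge locally in measure on $(0,\infty)$ to limits $\hat a$, $\hat b$. The functions $\nu_n$ converge to $\nu=\pi^{-1}\log|\hat a|$ in the space of Proposition~\ref{prop:data}. Formula \eqref{trace} holds for $q_0$ and every $\gamma\ge1$.
\end{lemma}

\begin{proof}
Split $w_n=w^l+w^c+w^r$ according to $x<-R$, $|x|\le R$, $x>R$. The quantity $\epsilon_R=\sup_n(\|w^l\|^2+\|w^r\|^2)$ tends to zero as $R\to\infty$. For $k>0$ put
$$
\Sm=\begin{pmatrix}\hat a&\overline{\hat b}\\ \hat b&\overline{\hat a}\end{pmatrix},\qquad
\mathbf D_+=e^{-\frac ik\sigma_3\int_0^Rw_n},\qquad \mathbf D_-=e^{-\frac ik\sigma_3\int_{-R}^0w_n}.
$$
Scattering matrices of potentials with consecutive supports multiply. After the renormalization this reads
\begin{equation}\label{prod}
\Sm_n=(\mathbf D_+\Sm^r\mathbf D_+^{-1})\ \Sm^c\ (\mathbf D_-^{-1}\Sm^l\mathbf D_-).
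\end{equation}
The matrices $\mathbf D_\pm$ are unitary. By Lemma~\ref{lem:small}(iii) the outer factors tend to the identity locally in measure as $R\to\infty$, uniformly in $n$. By Lemma~\ref{lem:small}(i) the middle factor is locally bounded in measure, uniformly in $n$ and $R$. For fixed $R$ it converges locally uniformly as $n\to\infty$. Hence $\Sm_n$ is a Cauchy sequence locally in measure.

The operator norm of $\Sm$ lies between $|a|$ and $2|a|$, and by \eqref{sys} the norm of $\Sm^c$ is at most $\exp\big((1+1/k)\int|w^c|\big)$. Thus \eqref{prod} and Lemma~\ref{lem:small}(i) give
$$
\int_X\frac{s^2\nu_n(s)}{1+s^2}\,ds\le\epsilon_R+C_R|X|
$$
for every measurable $X\subset(0,\infty)$. Moreover, by \eqref{trace} and \eqref{wgamma},
$$
\int_\gamma^\infty\nu_n\le2\|(\partial+2\gamma)^{-1}q_n\|^2,
$$
which tends to zero as $\gamma\to\infty$ uniformly in $n$. Vitali's theorem gives the convergence of $\nu_n$.

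Let $\mathcal N(\lambda;w)$ be the number of $\kappa_j$ exceeding $\lambda$. Imposing the two conditions $\psi(\pm R)=0$ in \eqref{form} gives
$$\mathcal N(\lambda;w_n)\le\mathcal N(\lambda;w^l)+\mathcal N(\lambda;w^r)+C_R,$$
because the number of negative Dirichlet eigenvalues on $[-R,R]$ is bounded uniformly in $n$. Consequently
$$
\sum_j\min(\kappa_{j,n},\delta)^3=3\int_0^\delta\lambda^2\mathcal N(\lambda;w_n)\,d\lambda\le\epsilon_R+C_R\delta^3 .
$$
Together with $\kappa_{j,n}\to\kappa_j$ and $\kappa_{j,n}^3\le1/j$, this shows that $(\kappa_{j,n})_j\to(\kappa_j)_j$ in $\ell^3$. We can now pass to the limit in \eqref{trace}.
\end{proof}

Interlacing two approximating sequences shows that $\nu$ depends only on $q_0$. If $q_0\in L^2$, then $\|w_\gamma\|\le\|q_0\|/\gamma$, and so
$$2\gamma w_\gamma=2\gamma(\partial+2\gamma)^{-1}(q_0-w_\gamma^2)\to q_0\quad\text{in }L^2\text{ as }\gamma\to\infty.$$
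Multiplying \eqref{trace} by $4\gamma^2$ and letting $\gamma\to\infty$ we obtain \eqref{traceL2}. This proves Proposition~\ref{prop:data}.

\subsection{Time evolution}

Let $q(t)$ be a Schwartz solution with $\|q(0)\|_{H^{-1}}<1/10$. Since $\kappa_1<1$ at all times, $w(t)=\partial_x\log f_-(t,x,i)-1$ is a Schwartz function with $\G(w(t))=q(t)$. The computation leading to \eqref{trace} shows that $\int w(t)$ and $\|w(t)\|<1/5$ are constant. By \eqref{lax} with $k=i$, the function $w$ solves the Gardner equation
\begin{equation}\label{gardner}
w_t=\partial_x(2w^3+6w^2-w_{xx}).
\end{equation}
At time $t$ the relation \eqref{rel} holds with
\begin{equation}\label{betat}
\beta=\hat b(k)\exp\Big(i(8k^3t+2kx)+\frac{2i}k\Delta(t,x)\Big),\qquad
\Delta(t,x)=\int_x^\infty w(t)-\int_0^\infty w(0),
\end{equation}
where $\hat a$ and $\hat b$ are the data of $w(0)$.

\begin{lemma}\label{lem:drift}
For $t\ge1$ and $x\in\R$ we have $\big|\Delta(t,x)+\int_0^xw(0)\big|\le Ct^{1/3}$, with an absolute constant $C$.
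\end{lemma}

\begin{proof}
Let $L=t^{2/3}$ and $\phi=\phi_0((\cdot-x)/L)$, where $\phi_0$ is smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. By \eqref{gardner},
$$
\frac d{dt}\int w^2\phi=\int w^2\phi'''-\int(3w_x^2+3w^4+8w^3)\phi',\qquad
\frac d{dt}\int w\phi=\int w\phi'''-\int(2w^3+6w^2)\phi' .
$$
Since $8|w|^3\le2w^4+8w^2$, the first identity gives $\int_0^t\!\int w^4\phi'\le C(1+t/L)$. The second then gives $|\int(w(t)-w(0))\phi|\le C(1+t/L)$. Replacing $\phi$ by $\mathbf 1_{(x,\infty)}$ costs at most $CL^{1/2}$.
\end{proof}

We return to the rough solution $q$. Let $q_n(t)=\G(w_n(t))$ be the solutions with the initial data of Section~\ref{sec:rough}. By \cite{KV} and Lemma~\ref{lem:rough}, for each $t\ge1$ we can choose $n=n(t)\geq t$ so that
\begin{equation}\label{choice}
\begin{gathered}
\|q_n(t)-q(t)\|_{H^{-1}}+\|w_n(0)-w_0\|+\sup_j|\kappa_{j,n}-\kappa_j|\le1/t,\\
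\big|\{k\in[1/t,t]:\ |\hat a_n-\hat a|+|\hat b_n-\hat b|>1/t\}\big|\le1/t .
\end{gathered}
\end{equation}
From now on $w^t=w_{n(t)}(t,\cdot)$, and $\hat a^t$, $\hat b^t$, $\Delta^t(x)$ refer to the same Schwartz solution. By Lemma~\ref{lem:drift},
\begin{equation}\label{Delta}
\Delta^t(x)=-\int_0^xw_0+O\big(t^{1/3}+|x|^{1/2}/t\big).
\end{equation}
Since $w_0\in L^2$, we also have $\int_0^xw_0=o(|x|^{1/2})$ as $|x|\to\infty$. Finally, Lemma~\ref{lem:rough} gives
\begin{equation}\label{total}
\lim_{t\to\infty}\|w^t\|^2=\sum_jE(\kappa_j)+24\int_0^\infty\rho(k)\,k\,dk,\qquad
\rho(k)=\frac{k\,\nu(k)}{6(1+k^2)} .
\end{equation}

\subsection{Local analysis at the stationary point}

Let $\chi(y)=\frac12e^{-|y|}$. For $k>0$ and $x=-12tk^2+\sqrt t\,y$ define
$$
W_{t,k}(y)=\sqrt t\,w^t(x),\qquad N_t(k)=\|W_{t,k}\|^2_{L^2(\chi dy)},
$$
$$
d_t(k)=\min_{\vartheta\in\R}\big\|W_{t,k}-\sqrt{2\rho(k)}\cos(\Theta(t,x)+\vartheta)\big\|_{L^2(\chi dy)} .
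$$

\begin{proposition}\label{prop:local}
For almost every $k_0>0$ we have $\liminf_{t\to\infty}N_t(k_0)\ge\rho(k_0)$. Moreover, $d_t(k_0)\to0$ along every sequence $t\to\infty$ along which $N_t(k_0)\to\rho(k_0)$.
\end{proposition}

\begin{proof}
Let $k_0$ be a point of approximate continuity of $\hat a$ and $\hat b$ at which the values $a_0=\hat a(k_0)$, $b_0=\hat b(k_0)$ satisfy $|a_0|^2-|b_0|^2=1$. Consider a sequence $t\to\infty$ along which $N_t(k_0)$ is bounded. Write $W_t=W_{t,k_0}$, $x_0=-12tk_0^2$ and $x=x_0+\sqrt t\,y$. After passing to a subsequence,
$$
W_t\rightharpoonup D,\qquad W_t\,e^{2ik_0\sqrt t\,y}\rightharpoonup Z\qquad\text{weakly in }L^2(\chi dy).
$$

\emph{Step 1: rescaling.} Let $r=k_0/2$ and $\Omega=\{|k-k_0|<r,\ \Im k>0\}$. With $z=k-k_0$, the function
$$\zeta=\frac{\sqrt t\,z}{1+z^2/r^2}$$
maps $\Omega$ conformally onto $\C_+$. For bounded $\zeta$ we have $\sqrt t\,z=\zeta+O(1/t)$. Put
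$$
\vartheta_t=-16tk_0^3+\frac{2\Delta^t(x_0)}{k_0},\qquad
\varphi_t(y)=\vartheta_t+2k_0\sqrt t\,y-\frac2{k_0}\int_0^yW_t .
$$
We may assume that $e^{i\vartheta_t}$ converges. With $\M$ the matrix of $w^t$, define
$$
\M_t(y,\zeta)=\frac{a_0}{\hat a^t(k)}\,e^{i\varphi_t\sigma_3/2}\,\M(x,k)\,e^{-i\varphi_t\sigma_3/2}.
$$
By \eqref{Mode},
\begin{equation}\label{odet}
\partial_y\M_t=-i\Big(\sqrt t\,z-\Big(\frac1k-\frac1{k_0}\Big)W_t\Big)[\sigma_3,\M_t]
+W_t\begin{pmatrix}0&(1+i/k)e^{i\varphi_t}\\(1-i/k)e^{-i\varphi_t}&0\end{pmatrix}\M_t .
\end{equation}
For real $k$, the relation \eqref{rel} takes the following form for the entries of $\M_t$:
\begin{equation}\label{relt}
\frac1{\overline{\hat a^t}}\,(A_-,B_-)=\frac{a_0}{\overline{a_0}}\,(\overline{A_+},\overline{B_+})+\frac{\beta_t}{\overline{\hat a^t}}\,(B_+,A_+),\qquad \beta_t=\beta e^{-i\varphi_t}.
\end{equation}
Using \eqref{betat} and $\Delta^t(x)=\Delta^t(x_0)-\int_0^yW_t$ we find
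$$
\beta_t=\hat b^t(k)\exp\Big(i\Big[24k_0tz^2+8tz^3+2\sqrt t\,zy+2\Big(\frac1k-\frac1{k_0}\Big)\Delta^t(x)\Big]\Big).
$$
By \eqref{Delta}, $\Delta^t(x)=o(\sqrt t)$ for fixed $y$. The exceptional set in \eqref{choice} has measure $o(t^{-1/2})$. By the choice of $k_0$ it follows that, in measure on bounded intervals of the real $\zeta$ axis,
\begin{equation}\label{limdata}
\hat a^t\to a_0,\qquad\beta_t\to b_0\,e^{i(24k_0\zeta^2+2\zeta y)} .
\end{equation}

\emph{Step 2: a Hardy space bound.} We claim that $\M_t(y,\cdot)$ is bounded in $H^{3/2}(P)$, uniformly in $t$ and in $y$ from a compact set. The constants in this step may depend on that set, on $k_0$, and on the bound for $N_t(k_0)$.

For $k\in\overline\Omega$ let $\lambda=\sqrt{1+k^2}$ with $\Re\lambda>0$, so that $\Im\lambda\ge c\,\Im k$. To a solution $u$ of \eqref{sys} associate the vector
$$
(\psi_1,\psi_2)=\big(u_1+u_2,\ -\lambda^{-1}((1+ik)u_1+(1-ik)u_2)\big).
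$$
This linear change of variables and its inverse are bounded on $\overline\Omega$. With $v=1+w^t$ it gives the Dirac system $\psi_1'=v\psi_1+\lambda\psi_2$, $\psi_2'=-\lambda\psi_1-v\psi_2$, whence
\begin{equation}\label{flux}
\big(\Im\overline{\psi_1}\psi_2\big)'=-\Im\lambda\,(|\psi_1|^2+|\psi_2|^2).
\end{equation}
Let the images of the columns $\M_-$, $\M_+$ of $\M(x,k)$ be $g_-(1,-m_-)$ and $g_+(1,m_+)$. By \eqref{flux}, $\Im m_\pm>0$ in $\Omega$. For real $k$ the quantity $\Im\overline{\psi_1}\psi_2$ is constant, and $|g_\pm|^2\Im m_\pm=k/\lambda$. All these functions are continuous on $\overline\Omega$. Put
$$\Gamma(k)=\max_\pm\frac{1+|m_\pm|^2}{\Im m_\pm}.$$
By \eqref{flux}, the two quotients are comparable to $|u^\pm(x)|^2/(\Im\lambda\int|u^\pm|^2)$, with the integrals taken over $(x,\infty)$ and $(-\infty,x)$ respectively. By \eqref{sys},
$$
|u(x')|\ge|u(x)|\exp\Big(-|x'-x|\,\Im k-C\Big|\int_x^{x'}|w^t|\Big|\Big).
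$$
Restricting the integrals to intervals of length $1$ we get $\Gamma(k)\le C/\Im k$ in $\Omega$. Let $k_*=k_0+it^{-1/2}(1+o(1))$ be the point corresponding to $\zeta=i$. On $|x'-x|\le\sqrt t$ the integral of $|w^t|$ equals $\int_{y-1}^{y+1}|W_t|\le C$. Restricting to intervals of length $\sqrt t$ we therefore get $\Gamma(k_*)\le C$.

The determinant $|\hat a^t|$ is comparable to $|g_+g_-|\,|m_++m_-|$. Hence
\begin{equation}\label{quot}
\frac{|\M_\pm|^2}{|\hat a^t|^2}\le C\,\frac{1+|m_\pm|^2}{|g_\mp|^2\,|m_++m_-|^2}.
\end{equation}
By Lemma~\ref{lem:small}(ii), applied to the half-line potentials, $|g_\mp|^2(1+|m_\mp|^2)\ge c|A_\mp|^2\ge c'$. We also have
\begin{equation}\label{angle}
|m_++m_-|\ge\Im m_++\Im m_-\ge\frac2\Gamma\sqrt{(1+|m_+|^2)(1+|m_-|^2)} .
\end{equation}
Thus $|\M/\hat a^t|\le C\Gamma\le C/\Im k$ on the semicircle. There the harmonic measure of $\Omega$ at $k_*$ is at most $Ct^{-1/2}\,\Im k\,|dk|$, so the semicircle contributes $O(t^{-1/2})$ to the integral of $|\M/\hat a^t|^{3/2}$. On the diameter, \eqref{quot} and $|g_\mp|^2\Im m_\mp=k/\lambda$ give $|\M/\hat a^t|^2\le Ch$, where
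$$
h=\frac{(1+|m_+|^2)\Im m_-+(1+|m_-|^2)\Im m_+}{|m_++m_-|^2}=\Im\frac{m_+m_--1}{m_++m_-}.
$$
This function is positive and harmonic in $\Omega$, so its integral over the diameter against harmonic measure is at most $h(k_*)$. By \eqref{angle}, $h(k_*)\le\Gamma(k_*)/2\le C$. The claim follows.

\emph{Step 3: the limit.} By Step 2 and \eqref{odet}, the matrices $\M_t$ are locally bounded and locally equicontinuous on $\R\times\C_+$. Along a subsequence they converge locally uniformly to a matrix $\M_\infty$. For each $y$ the limit has entries in $H^{3/2}(P)$, and the boundary values converge weakly in $L^{3/2}(P)$.

The functions $1/\hat a^t$ are uniformly bounded in $\Omega$ by Lemma~\ref{lem:small}(ii), so \eqref{limdata} implies $\hat a^t\to a_0$ for every $\zeta\in\C_+$. Hence $\det\M_t=a_0^2/\hat a^t\to a_0$, and (M1) holds. The coefficients in \eqref{relt} are bounded by $1$ and converge in measure. We may therefore pass to the weak limit, which gives (M3) with $\tau=6k_0$. The coefficients of \eqref{odet} converge weakly in $L^2_{\rm loc}$, which gives (M2) with
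$$
Q(y)=(1+i/k_0)\,\big(\lim e^{i\vartheta_t}\big)\,Z(y)\exp\Big(-\frac{2i}{k_0}\int_0^yD\Big).
$$
By Proposition~\ref{prop:model}, $|Q|^2=\nu(k_0)/(12k_0)$, and for a constant $Z_0$
\begin{equation}\label{Z}
Z(y)=Z_0\exp\Big(\frac{iy^2}{24k_0}+\frac{2i}{k_0}\int_0^yD\Big),\qquad|Z_0|^2=\frac{\rho(k_0)}2 .
\end{equation}

\emph{Step 4: conclusion.} By the definition of $D$ and $Z$, \eqref{Z} and the Riemann--Lebesgue lemma,
$$
\big\|W_t-D-2\Re\big(Ze^{-2ik_0\sqrt t\,y}\big)\big\|^2_{L^2(\chi dy)}=N_t(k_0)-\|D\|^2_{L^2(\chi dy)}-\rho(k_0)+o(1).
$$
This proves the first assertion. If $N_t(k_0)\to\rho(k_0)$, then $D=0$ and the left side tends to zero. Since
$$
\Theta(t,x)=\Theta(t,x_0)-2k_0\sqrt t\,y+\frac{y^2}{24k_0}+o(1)
$$
for each $y$, we get $d_t(k_0)\to0$ along our subsequence. Every subsequence has such a further subsequence, and the second assertion follows.
\end{proof}

\subsection{Local analysis at the solitons}

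Let $k=i\kappa$, with $\kappa$ in a compact subset of $(0,1/2]$, and let $w\in L^2$, $\|w\|\le1/5$. The first column of $\M$ is determined by
$$
A_-(x)=1+\Big(1+\frac1\kappa\Big)\int_{-\infty}^xwB_-,\qquad
B_-(x)=\Big(1-\frac1\kappa\Big)\int_{-\infty}^xe^{-2\kappa(x-y)-\frac2\kappa\int_y^xw}\,w(y)A_-(y)\,dy .
$$
The exponential is at most $Ce^{-\kappa(x-y)}$, and
$$\iint_{y<x'<x}|w(x')|\,e^{-\kappa(x'-y)}|w(y)|\,dy\,dx'\le\kappa^{-1}\|w\|^2_{L^2(-\infty,x)}.$$
Hence the iteration of these Volterra equations converges without the assumption $w\in L^1$. The second column is treated in the same way, and we obtain
\begin{equation}\label{volt}
|A_-(x)-1|+|B_-(x)|\le C\|w\|_{L^2(-\infty,x)},\qquad|A_+(x)-1|+|B_+(x)|\le C\|w\|_{L^2(x,\infty)} .
\end{equation}

\begin{lemma}\label{lem:bog}
Let $\|w\|\le1/5$ and $0<\kappa\le1/2$. Suppose that \eqref{sys} with $k=i\kappa$ has a real solution $u\in L^2$, $u\ne0$. Then $\|w\|^2\ge E(\kappa)$. If equality holds and $|u_1+u_2|$ attains its maximum at $0$, then $w$ is a Schwartz function $V_\kappa$ that depends only on $\kappa$, and $\G(V_\kappa)=-2\kappa^2\sech^2(\kappa x)$.
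\end{lemma}

\begin{proof}
By Gronwall's inequality on unit intervals, $u$ is bounded. The solution $\exp(\kappa x+\kappa^{-1}\int_0^xw)\,(A_-,B_-)^T$ tends to zero at $-\infty$, so its Wronskian with $u$ vanishes. By \eqref{volt}, $u_2/u_1\to0$ at $-\infty$. Likewise $u_1/u_2\to0$ at $+\infty$. With $\psi=u_1+u_2$, the function
$$
f=1+w-\frac{\psi'}\psi=\frac{(1-\kappa)u_1+(1+\kappa)u_2}{u_1+u_2}
$$
is a continuous path in the circle $\R\cup\{\infty\}$ from $f(-\infty)=1-\kappa$ to $f(+\infty)=1+\kappa$. Where it is finite,
$$
f'=1-\kappa^2-2(1+w)f+f^2=-F(f)-2wf,\qquad F(f)=\kappa^2-(f-1)^2 .
$$
In particular $f\exp(2\int_0^x(1+w))$ is increasing, so the path cannot cross $0$ downwards. Hence there is an interval $I$, possibly infinite, on which $1-\kappa<f<1+\kappa$, and at whose left and right ends $f$ tends to $1-\kappa$ and $1+\kappa$. On $I$ we have $4f^2w^2=(F+f')^2=(F-f')^2+4Ff'$. Since $\int_{1-\kappa}^{1+\kappa}F(f)f^{-2}df=E(\kappa)$,
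$$
\int_Iw^2=E(\kappa)+\int_I\frac{(F(f)-f')^2}{4f^2}\,dx .
$$
This proves the inequality. In the case of equality $f'=F(f)$ on $I$, which forces $I=\R$ and $w=-F(f)/f$. Then $g=\psi'/\psi=(1-\kappa^2)/f-1$ satisfies $g'=g^2-\kappa^2$ and $g(0)=0$. Thus $g=-\kappa\tanh(\kappa x)$. This determines $f$ and $w$, and $\G(w)=g'+g^2-\kappa^2=-2\kappa^2\sech^2(\kappa x)$.
\end{proof}

Fix an eigenvalue $-\kappa_j^2$ of $q_0$. For large $t$ let $\kappa=\kappa_{j,n(t)}$, and let $\psi^t$ be the corresponding real normalized eigenfunction for $w^t$. We define $x_j(t)$ as a point where $|\psi^t|$ attains its maximum.

\begin{proposition}\label{prop:sol}
We have
\begin{equation}\label{xj}
x_j(t)=4\kappa_j^2t-\frac1{\kappa_j^2}\int_0^{4\kappa_j^2t}w_0+O(t^{1/3}).
\end{equation}
Every weak limit point $V$ of $w^t(\cdot+x_j(t))$ as $t\to\infty$ satisfies $\|V\|^2\ge E(\kappa_j)$, with equality only if $V=V_{\kappa_j}$.
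\end{proposition}

\begin{proof}
By \eqref{form}, a normalized eigenfunction $\psi$ with eigenvalue $-\kappa^2$ satisfies
$$
\|\psi'\|^2+\kappa^2\le2\|w\|\,\|\psi\|_\infty(\|\psi'\|+1),\qquad\|\psi\|_\infty^2\le\|\psi'\| .
$$
Hence $\|\psi\|_{H^1}\le C$ and $c\le\|\psi\|_\infty\le C$, with constants depending only on $\kappa_j$. By \eqref{jost} and the evolution of the eigenfunctions, the $n$th Schwartz solution has, at every time $s$,
$$
\psi(s,x)=\hat c_\pm\exp\Big(\pm\Big[4\kappa^3s-\kappa x+\frac{\Delta(s,x)}\kappa\Big]\Big)(A_\pm+B_\pm),
$$
where the constants $\hat c_\pm$ depend on $n$. Take $s=0$ and $x=\pm R$. By \eqref{volt} and the convergence of $w_n(0)$ in $L^2$, we can choose $R$ independent of $n$ so that $|A_\pm+B_\pm|\ge1/2$ there. Therefore $|\hat c_\pm|\le C$ uniformly in $n$. Now take $s=t$ and $x=x_j(t)$. Both signs together with \eqref{volt} give
$$
\big|\kappa x_j(t)-4\kappa^3t-\Delta^t(x_j(t))/\kappa\big|\le C .
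$$
By \eqref{Delta} and \eqref{choice} we first obtain $x_j(t)=4\kappa_j^2t+O(t^{1/2})$. The integral of $w_0$ between $4\kappa_j^2t$ and $x_j(t)$ is then $O(t^{1/4})$, and \eqref{xj} follows.

The solutions $u^t$ of \eqref{sys} that correspond to $\psi^t$ are bounded in $L^2$, hence in $L^\infty$, and they are equicontinuous. Suppose that $w^t(\cdot+x_j(t))\rightharpoonup V$. Along a subsequence $u^t(\cdot+x_j(t))$ converges locally uniformly. Since \eqref{sys} is linear in $w$, the limit is an $L^2$ solution for the potential $V$ and $k=i\kappa_j$. For this solution $|u_1+u_2|$ has a positive maximum at $0$. It remains to apply Lemma~\ref{lem:bog}.
\end{proof}

\section{Asymptotic analysis. Proof of the theorems}\label{sec:proofs}

\subsection{Exhaustion of the mass}

Put $M_{\rm rad}=24\int_0^\infty\rho(k)\,k\,dk$. The change of variables $x_0=-12tk^2$ gives
$$
24\int_0^\infty N_t(k)\,k\,dk=\int_\R(w^t)^2X_t\,dx,\qquad X_t(x)=\int_{x/\sqrt t}^\infty\chi(y)\,dy\in[0,1].
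$$
Take any sequence $t\to\infty$, and a subsequence along which $w^t(\cdot+x_j(t))\rightharpoonup V_j$ for every $j$. By \eqref{xj} the points $x_j(t)$ move apart, and $X_t\to0$ in their neighborhoods. By Proposition~\ref{prop:sol},
$$
\liminf\int(w^t)^2(1-X_t)\ge\sum_j\|V_j\|^2\ge\sum_jE(\kappa_j).
$$
By Proposition~\ref{prop:local} and Fatou's lemma,
$$
\liminf\int(w^t)^2X_t\ge M_{\rm rad}.
$$
By \eqref{total}, the sum of the two integrals tends to $\sum E(\kappa_j)+M_{\rm rad}$. Hence all these inequalities are equalities, and both lower limits are limits. The sequence was arbitrary, so as $t\to\infty$
\begin{equation}\label{weaksol}
w^t(\cdot+x_j(t))\rightharpoonup V_{\kappa_j},\qquad\|V_{\kappa_j}\|^2=E(\kappa_j),
\end{equation}
and $\int N_t\,k\,dk\to\int\rho\,k\,dk$. Moreover, $\int(\rho-N_t)_+\,k\,dk\to0$ by Proposition~\ref{prop:local} and dominated convergence. Thus $N_t\to\rho$ in $L^1(k\,dk)$.

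Every sequence of times therefore has a subsequence along which $N_t\to\rho$ almost everywhere, and along it $d_t\to0$ almost everywhere by Proposition~\ref{prop:local}. Since $d_t^2\le2N_t+4\rho$, we conclude that
\begin{equation}\label{dto0}
\int_0^\infty d_t(k)^2\,k\,dk\to0 .
\end{equation}

\subsection{Construction of the phase}

For $F\in L^2(\R)$ vanishing on $(0,\infty)$ and a real function $\omega$, put
$$
\W_t[F](x)=t^{-1/2}\Re\big(F(x/t)\,e^{i(\Theta(t,x)+\omega(t,x))}\big),
$$
so that $\|\W_t[F]\|\le\|F\|$. We regard $k=\sqrt{-\xi/12}$ as a function of the argument $\xi$ of $F$. Suppose that $\|\partial_x\omega\|_\infty\to0$. Then the following hold as $t\to\infty$.
\begin{enumerate}
\item[(W1)] $\|\W_t[F]\|^2\to\frac12\|F\|^2$.
\item[(W2)] $\sup_x\|\W_t[F]\|_{L^2(x,x+1)}\to0$.
\item[(W3)] If $F$ has bounded support, then $(\partial+2)\W_t[F]-\W_t[(2-2ik)F]\to0$ in $H^{-1}$.
\end{enumerate}
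By density it suffices to check these for $F\in C_c^\infty(-\infty,0)$. Since $\partial_x\Theta=-2k$, (W1) follows by one integration by parts and (W3) by differentiation, while (W2) is obvious.

We shall use the amplitude
$$
B(\xi)=\frac{\sqrt{k\,\nu(k)/3}}{1-ik},\quad\xi<0,\qquad|B|^2=2\rho(k),\qquad\|B\|^2=2M_{\rm rad}.
$$

\begin{lemma}\label{lem:phase}
There is a function $\omega$ satisfying \eqref{slow} such that $\langle w^t,\W_t[B]\rangle\to M_{\rm rad}$.
\end{lemma}

\begin{proof}
Fix $L>4$ and let $\ell=L\sqrt t$. For $x_0<0$ put
$$
e_t(x_0)=\min_{\vartheta\in[0,2\pi]}\int_{x_0-\ell}^{x_0}\Big|w^t-t^{-1/2}\Re\big(B(x/t)e^{i(\Theta+\vartheta)}\big)\Big|^2dx .
$$
Replacing $B(x/t)$ by $B(x_0/t)$ and using $\chi\ge\frac12e^{-L}$ on $[-L,0]$, we get
$$
\frac1\ell\int_{-\infty}^0e_t(x_0)\,dx_0\le C_L\int_0^\infty d_t(k)^2k\,dk+2\sup_{|h|\le L/\sqrt t}\|B(\cdot+h)-B\|^2 .
$$
The right side tends to zero by \eqref{dto0}. The left side is the mean of $\sum_{m\ge0}e_t(x_*-m\ell)$ over $x_*\in(-\ell,0)$. Hence we can choose $x_*=x_*(t)$ so that this sum tends to zero. The minimizing constants form a step function with values in $[0,2\pi]$, which we extend by zero to $(x_*,\infty)$.

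Let $\omega$ be the moving average of this step function over intervals of length $2\sqrt{Lt}$. Then $|\partial_x\omega|\le\pi(Lt)^{-1/2}$. The averaging changes the step function only within an $\ell$-periodic set of density $2L^{-1/2}$. Since $\ell/t\to0$, the integral of $t^{-1}|B(x/t)|^2$ over this set tends to $2L^{-1/2}\|B\|^2$. Consequently
$$
\limsup_{t\to\infty}\|w^t-\W_t[B]\|^2_{L^2(-\infty,x_*)}\le CL^{-1/2},
$$
with $C$ independent of $L$.

Now let $L=L(t)\le t^{1/4}$ tend to infinity sufficiently slowly. Then $\omega$ satisfies \eqref{slow}, and $w^t-\W_t[B]\to0$ in $L^2(-\infty,x_*)$. Since $x_*/t\to0$, the norm of $\W_t[B]$ in $L^2(x_*,\infty)$ tends to zero. The assertion follows from (W1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The first relation in \eqref{slow} follows from \eqref{xj}. Put $V^J=\sum_{j\le J}V_{\kappa_j}(\cdot-x_j(t))$. The terms of this sum and $\W_t[B]$ are asymptotically orthogonal. By \eqref{total}, \eqref{weaksol}, (W1) and Lemma~\ref{lem:phase},
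\begin{equation}\label{wres}
\lim_{t\to\infty}\big\|w^t-V^J-\W_t[B]\big\|^2=\sum_{j>J}E(\kappa_j).
\end{equation}

Let $B_K=B\mathbf 1_{\{k\le K\}}$. The kernel of $(\partial+2)^{-1}$ decays exponentially, so
$$
\|fg\|_{H^{-1}}\le C\|g\|\sup_x\|f\|_{L^2(x,x+1)} .
$$
By (W2), the product of $\W_t[B_K]$ with itself or with $V^J$ tends to zero in $H^{-1}$. So does the product of two different terms of $V^J$. Since $(2-2ik)B=\sqrt{4k\nu/3}$, Lemma~\ref{lem:bog} and (W3) give
$$
\G\big(V^J+\W_t[B_K]\big)-q^{J,K}(t)\to0\quad\text{in }H^{-1}.
$$
Finally, $\G(w^t)-q(t)\to0$ in $H^{-1}$ by \eqref{choice}. The Lipschitz continuity of $\G$ and \eqref{wres} yield
$$
\limsup_{t\to\infty}\|q(t)-q^{J,K}(t)\|_{H^{-1}}\le C\Big(\sum_{j>J}E(\kappa_j)\Big)^{1/2}+C\|B-B_K\| .
$$
The right side tends to zero as $J,K\to\infty$. \qed

\subsection{Proof of Theorem~\ref{thm:L2} and Corollary~\ref{cor:mass}}

Let $q_0\in L^2$. Approximating $q_0$ in $L^2$ by Schwartz functions, whose norm is conserved, we see that $\|q(t)\|\le\|q_0\|$. Put
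$$
M_{J,K}=\frac{16}3\sum_{j\le J}\kappa_j^3+16\int_0^Kk^2\nu(k)\,dk ,
$$
so that $M_{J,K}\le\|q_0\|^2$ by \eqref{traceL2}. By (W1), for $J'\ge J$ and $K'\ge K$,
$$
\|q^{J,K}(t)\|^2\to M_{J,K},\qquad\langle q^{J',K'}(t),q^{J,K}(t)\rangle\to M_{J,K}.
$$
Fix $J$, $K$ and $\delta>0$. Replacing the amplitude in \eqref{ansatz} by a nearby function in $C_c^\infty(-\infty,0)$, we write $q^{J,K}(t)$ as the sum of a function bounded in $H^1$ for large $t$ and a function of $L^2$ norm at most $\delta$. Therefore
$$
\limsup_{t\to\infty}\big|\langle q(t)-q^{J',K'}(t),q^{J,K}(t)\rangle\big|\le C_\delta\limsup_{t\to\infty}\|q(t)-q^{J',K'}(t)\|_{H^{-1}}+2\delta\|q_0\| .
$$
Let $J',K'\to\infty$ and then $\delta\to0$. By Theorem~\ref{thm:main} we obtain $\langle q(t),q^{J,K}(t)\rangle\to M_{J,K}$. Hence
$$
\limsup_{t\to\infty}\|q(t)-q^{J,K}(t)\|^2\le\|q_0\|^2-M_{J,K},
$$
which tends to zero as $J,K\to\infty$ by \eqref{traceL2}. Since $\|q^{J,\infty}(t)-q^{J,K}(t)\|^2\le32\int_K^\infty k^2\nu\,dk$, the first assertion of Theorem~\ref{thm:L2} follows.

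The function $w_0=(\partial+2)^{-1}(q_0-w_0^2)$ is now bounded and continuous. Integrating $q_0=\G(w_0)$ gives $\int_0^Xq_0=2\int_0^Xw_0+O(1)$, and \eqref{shift} follows from \eqref{xj}.

To prove Corollary~\ref{cor:mass}, let $\phi\ge0$ be bounded and continuous. In $\int\phi(x/t)q(t,x)^2dx$ we replace $q$ by $q^{J,\infty}$, with an error that is small for large $J$. The cross terms tend to zero. The $j$th soliton contributes $\frac{16}3\kappa_j^3\phi(4\kappa_j^2)$ in the limit. The contribution of the wave is given by (W1) with $F=\sqrt{4k\nu\phi/3}$. This identifies the limit measure. It has no atom at $0$, which gives the last assertion. \qed

\section{The confluent hypergeometric model}\label{sec:model}

It remains to prove Proposition~\ref{prop:model}. Passing to the variables $(y/\sqrt\tau,\sqrt\tau\,\zeta)$ reduces it to the case $\tau=1$.

\emph{Existence.} If $\nu_0=0$, take $Q=0$ and $\M=\operatorname{diag}(a_0,1)$. Let $\nu_0>0$. With $D_p$ the parabolic cylinder function, put $H_p(s)=e^{s^2/4}D_p(s)$. This is the entire continuation of the confluent hypergeometric function $2^{p/2}U(-p/2,1/2,s^2/2)$. We use the following facts \cite[Sections 12.2, 12.7--12.9]{DLMF}:
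$$
H_p''-sH_p'+pH_p=0,\qquad H_p'=pH_{p-1},
$$
and, as $s\to\infty$ in the sector $-3\pi/4\le\arg s\le\pi/4$,
\begin{equation}\label{pc}
H_p(s)=s^p\big(1+O(|s|^{-2})\big)+O(|s^{-p-1}|),
\end{equation}
where the last term may be omitted on the ray $\arg s=\pi/4$.

Choose $\alpha$ with $|\alpha|^2=\nu_0/2$, and let $Q^0=\alpha e^{iy^2/4}$ and $\eta=y+4\zeta$. Define
$$
A_-=e^{\pi\nu_0/4}H_{i\nu_0}\big(e^{-3\pi i/4}\eta/\sqrt2\big),\qquad B_-=\partial_yA_-/Q^0,
$$
$$
A_+(y,\zeta)=\overline{A_-(-y,-\overline\zeta)},\qquad B_+(y,\zeta)=-\overline{B_-(-y,-\overline\zeta)} .
$$
Then $\partial_y^2A_-=\frac i2\eta\,\partial_yA_-+|\alpha|^2A_-$. This gives (M2) for the first column, and for the second column it follows because $Q^0$ is even. By \eqref{pc} all four functions are bounded for $\Im\zeta\ge0$. For real $\zeta$, \eqref{pc} also shows that $|A_\pm|\to1$ and $B_\pm\to0$ as $y\to\pm\infty$, and that $|A_-|\to e^{\pi\nu_0}$ as $y\to+\infty$. By (M2), the quantities $|A_\pm|^2-|B_\pm|^2$ do not depend on $y$ for real $\zeta$, so they equal $1$. Hence
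$$
(A_-,B_-)=a^0(\overline{A_+},\overline{B_+})+\beta^0(B_+,A_+),\qquad a^0=\det\M,\quad\beta^0=\overline{A_+}B_--\overline{B_+}A_- ,
$$
and $|a^0|^2-|\beta^0|^2=1$.

By construction, $a^0$ and $\beta^0e^{iy^2/4}$ are functions of $\eta$ alone. By (M2), $a^0$ and $\beta^0e^{-2i\zeta y}$ do not depend on $y$. It follows that $a^0$ is constant, and so is
$$b^0=\beta^0e^{-i(4\zeta^2+2\zeta y)}=\beta^0e^{iy^2/4}e^{-i\eta^2/4}.$$
Letting $y\to+\infty$ we find $|a^0|=e^{\pi\nu_0}=|a_0|$, and so $|b^0|=|b_0|$. Multiplying the first column by a unimodular constant rotates both $a^0$ and $b^0$, while changing $\arg\alpha$ rotates $b^0$ alone. We can therefore arrange that $a^0=a_0$ and $b^0=b_0$. Call the resulting bounded solution $\mathbf\Psi$, and its potential $Q^0$.

\emph{Uniqueness up to a phase.} Let $(Q,\M)$ be any solution. Condition (M3) says that on the real axis
$$
\M=\mathbf N\begin{pmatrix}a_0&0\\b_0e^{i(4\zeta^2+2\zeta y)}&1\end{pmatrix},\qquad
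\mathbf N=\begin{pmatrix}\overline{A_+}&B_+\\ \overline{B_+}&A_+\end{pmatrix}.
$$
The matrix $\mathbf\Psi$ has a factorization with the same right factor. Matrices of the form of $\mathbf N$ are closed under products and inverses. Hence $\mathbf C=\M\mathbf\Psi^{-1}$ has boundary values of that form.

The matrix $\mathbf\Psi^{-1}$ is bounded and analytic, so the entries of $\mathbf C$ belong to $H^1(P)$. On the boundary each entry is the complex conjugate of another one. An $H^1$ function whose conjugate is also in $H^1$ is constant, so $\mathbf C$ depends only on $y$. By (M2),
$$
\mathbf C'=-i\zeta[\sigma_3,\mathbf C]+\begin{pmatrix}0&Q\\ \overline Q&0\end{pmatrix}\mathbf C-\mathbf C\begin{pmatrix}0&Q^0\\ \overline{Q^0}&0\end{pmatrix}
$$
for every $\zeta\in\C_+$. Comparing two values of $\zeta$ we see that $\mathbf C$ is diagonal. Since $\det\mathbf C=1$, we have $\mathbf C=\operatorname{diag}(\overline c,c)$ with $|c|=1$. The diagonal entries of the last equation give $c'=0$, and the upper right entry gives $Q=\overline c^{\,2}Q^0$. This completes the proof of Proposition~\ref{prop:model}. \qed

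\end{document}
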